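\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}

\def\cI{\mathscr{I}}
\def\cF{\mathscr{F}}
\def\cG{\mathscr{G}}
\def\cO{\mathscr{O}}
\def\cP{\mathscr{P}}
\def\cJ{\mathscr{J}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pr}{pr}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}

\begin{document}
\title[The difference map and syzygies]{The difference map and syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(A,L)$ be a complex polarized abelian variety of dimension $g\geq 1$. The powers of $L$ are well understood: $L^2$ has no base points, and $L^{p+3}$ has property $(N_p)$ by a theorem of Pareschi \cite{P}. Here $(N_0)$ is projective normality, $(N_1)$ asks in addition that quadrics generate the homogeneous ideal, and so on (see \cite[Section 1.8.D]{La}). By convention, $(N_{-1})$ is basepoint-freeness. When $L$ is not a power, one looks instead for numerical conditions, in the spirit of Fujita's conjecture.

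All these properties are controlled by one invariant, introduced by Jiang and Pareschi \cite{JP}. Write $o$ for the origin and $\pi_M\colon A\to A$ for multiplication by $M$. For a rational number $t>0$, put
$$h^1_{\cI_o,L}(t):=\frac{1}{M^{2g}}\,h^1(A,\pi_M^*\cI_o\otimes L^{M^2t}\otimes Q),$$
where $M$ is a positive integer with $M^2t\in\mathbb Z$ and $Q\in\Pic^0(A)$ is general. The basepoint-freeness threshold is
$$\beta(L):=\inf\{t\in\mathbb Q_{>0}\mid h^1_{\cI_o,L}(t)=0\}.$$
For an integer $p\geq -1$, the inequality $\beta(L)<\frac{1}{p+2}$ implies $(N_p)$. This is due to \cite[Section 8]{JP} for $p\leq 0$ and to Caucci \cite[Theorem 1.1]{C} in general.

Building on the multiplier ideal method of Lazarsfeld, Pareschi and Popa \cite{LPP}, Ito \cite[Question 4.2]{I1} and Lozovanu \cite[Conjecture 7.1]{Lo} proposed a criterion for $(N_p)$ which involves only the degrees of abelian subvarieties. Caucci \cite{C} asked whether it holds in the following stronger form.

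\begin{conj}\label{conjecture}
Let $t>0$ be rational and put $D=tL$. Suppose that
\begin{equation}\label{degree}
(D^{\dim B}\cdot B)>(\dim B)^{\dim B}
\end{equation}
for every nonzero abelian subvariety $B\subseteq A$. Then $\beta(L)<t$.
\end{conj}

The main theorem of Jiang's paper \cite{J1} comes within a factor $2$ of this. It states that $\beta(L)<\frac1{p+2}$, and hence that $(N_p)$ holds, as soon as $(L^{\dim B}\cdot B)>(2(p+2)\dim B)^{\dim B}$ for all such $B$. We give a short proof of Jiang's theorem, in which the factor $2$ is not needed.

\begin{theo}\label{result}
Conjecture \ref{conjecture} holds in every dimension.
\end{theo}

The case $t=\frac1{p+2}$ reads as follows, and contains Jiang's theorem.

\begin{coro}\label{syzygies}
Let $p\geq -1$ be an integer. If
$$(L^{\dim B}\cdot B)>((p+2)\dim B)^{\dim B}$$
for every nonzero abelian subvariety $B\subseteq A$, then $\beta(L)<\frac1{p+2}$ and $L$ has property $(N_p)$.
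\end{coro}

As in \cite{J1}, we start from a divisor with a point of high multiplicity, whose multiplier ideal defines a subscheme $Z$. Jiang perturbs the divisor until $Z$ is a minimal lc center. He then studies $Z$ by means of subadjunction, generic vanishing and asymptotic multiplier ideals on a resolution, with a second argument when $Z$ is fibred by abelian subvarieties. We use none of these steps and need no information on the geometry of $Z$, which may be reducible and non-reduced. They are replaced by one computation with the difference map $Z\times Z\to A$ (Proposition \ref{key}). Apart from elementary facts, the proof of Theorem \ref{result} uses only base change, Nadel vanishing and Mukai's inversion formula.

\begin{rema}
Several cases of Conjecture \ref{conjecture} were known. Ito proved it for $g\leq 3$, and in all dimensions up to a factor $g$ (\cite{I1}, \cite{I2}; see also \cite{C} for surfaces). Jiang proved it for very general $(A,L)$, with finitely many possible exceptional polarization types in each dimension, and improved the bounds for fourfolds and simple fivefolds (\cite{J1}, \cite{J2}). As far as we know, the general case was open for $g\geq 4$.

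Our method also has precedents. The combination of Nadel vanishing with the Fourier--Mukai transform goes back to Ein and Lazarsfeld \cite{EL}. Replacing a $\mathbb Q$-divisor by a vector bundle is the point of view of Alvarado and Pareschi \cite{AP}, based on Mukai's semihomogeneous bundles. Lemma \ref{fourier} is standard: its first part is essentially in \cite{Mu}, and its second part is a case of the continuous global generation of Pareschi and Popa \cite[Proposition 2.13]{PP}. The direct image in the proof of Proposition \ref{key} is the restriction to $Z$ of a Pontryagin product, a tool that Pareschi applied to syzygies in \cite{P}.

The argument closest to Proposition \ref{key} that we know is due to Meng and Popa \cite{MP} (see also Huang and Jiang \cite{HJ}). They too show that a morphism of Pontryagin products is zero and then pass to cohomology. Their morphism vanishes by a symmetry of $\cO_A(\Theta)*\cO_A(\Theta)$, for a principal polarization $\Theta$, and their conclusion concerns the cohomology of $\cI_Z(\Theta)$. Ours vanishes because sections extend from $Z$ to $A$, and the conclusion concerns base points.
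\end{rema}

\section{General results}

We write $\tau_a$ for translation by $a\in A$, $\equiv$ for numerical equivalence, and $E(o)$ for the fibre of a vector bundle $E$ at $o$. Points are closed points. For a coherent sheaf $\cF$ on $A$, put
$$V(\cF):=\{P\in\Pic^0(A)\mid H^i(A,\cF\otimes P)\neq 0\text{ for some }i\geq 0\}.$$
This set is closed by semicontinuity. The sheaf $\cF$ is called IT$^0$ if $H^i(A,\cF\otimes P)=0$ for all $i>0$ and all $P\in\Pic^0(A)$.

By \emph{base change} we mean the following consequence of \cite[Theorem III.12.11]{H}. Let $f\colon X\to Y$ be a projective morphism of schemes of finite type over $\mathbb C$, not necessarily reduced. Let $\cG$ be a coherent sheaf on $X$, flat over $Y$, with no higher cohomology on any fibre $X_y$. Then $R^if_*\cG=0$ for $i>0$, and $f_*\cG$ is locally free with fibre $H^0(X_y,\cG|_{X_y})$ at $y$.

\subsection{The Fourier--Mukai transform}
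Let $\cP$ be the normalized Poincar\'e bundle on $A\times\Pic^0(A)$. Let $\Phi\colon\mathbf D^b(A)\to\mathbf D^b(\Pic^0(A))$ be the integral functor with kernel $\cP$, and let $\Psi$ be the one in the opposite direction. Mukai's inversion formula \cite[Theorem 2.2]{Mu} is
$$\Psi\circ\Phi\simeq(-1_A)^*[-g].$$
In particular $\Phi$ is faithful.

The normalization of $\cP$ identifies $P(o)$ with $\mathbb C$ for each $P\in\Pic^0(A)$. For a vector bundle $E$ on $A$ we can therefore set
$$W_E(P):=\{s(o)\mid s\in H^0(A,E\otimes P)\}\subseteq E(o).$$
Any other identification $P(o)\simeq\mathbb C$ gives the same subspace. Note that $E$ is generated by its global sections at $o$ exactly when $W_E(\cO_A)=E(o)$.

\begin{lemm}\label{fourier}
\leavevmode
\begin{itemize}
\item[(1)] If a coherent sheaf $\cF$ on $A$ is not locally free, then $V(\cF)$ is infinite.
\item[(2)] If $F$ is an IT$^0$ vector bundle on $A$, then the subspaces $W_F(P)$, for $P\in\Pic^0(A)$, span $F(o)$.
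\end{itemize}
\end{lemm}

\begin{proof}
(1) By base change, the sheaves $R^j\Phi(\cF)$ vanish outside $V(\cF)$. If $V(\cF)$ is finite, they have finite length. The functor $\Psi$ takes the skyscraper sheaf of a point to a line bundle, so it takes any sheaf of finite length to a locally free sheaf in degree $0$. Hence the spectral sequence $R^i\Psi(R^j\Phi(\cF))\Rightarrow\mathscr H^{i+j}(\Psi\Phi(\cF))$ degenerates, and $(-1_A)^*\cF\simeq\Psi(R^g\Phi(\cF))$ is locally free.

(2) A nonzero linear form $\lambda$ on $F(o)$ defines a nonzero morphism $F\to\mathbb C_o$. Its transform $\Phi(F)\to\cO_{\Pic^0(A)}$ is nonzero as well. By base change, this is a morphism of vector bundles whose fibre at $P$ is the map $H^0(A,F\otimes P)\to\mathbb C$, $s\mapsto\lambda(s(o))$. Thus $\lambda$ is nonzero on some $W_F(P)$.
\end{proof}

\subsection{Vector bundles and multiplier ideals}
We need three facts about the multiplier ideal $\cJ(\Delta)$ of an effective $\mathbb Q$-divisor $\Delta$ on $A$.
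\begin{itemize}
\item[(a)] The ideal $\cJ(\Delta)$ is nonzero, and it is contained in $\cI_o$ if $\mult_o\Delta\geq g$ (\cite[Proposition 9.3.2]{La}).
\item[(b)] As $\pi_M$ is \'etale, $\pi_M^*\cJ(\Delta)=\cJ(\pi_M^*\Delta)$ (\cite[Example 9.5.44]{La}).
\item[(c)] If $N$ is a line bundle and $N-\Delta$ is ample, then $N\otimes\cJ(\Delta)$ has no higher cohomology (Nadel vanishing, \cite[Theorem 9.4.8]{La}).
\end{itemize}

\begin{defn}
Let $D$ be a $\mathbb Q$-divisor on $A$, taken up to numerical equivalence. A vector bundle $E$ is \emph{of class $D$} if, for some $M\geq 1$, we have $\pi_M^*E\simeq\bigoplus_jN_j$ with line bundles $N_j\equiv\pi_M^*D$.
\end{defn}

\begin{lemm}\label{class}
Let $D$ be ample and let $E$ be of class $D$.
\begin{itemize}
\item[(1)] For $a\in A$ and $P\in\Pic^0(A)$, the bundles $\tau_a^*E$ and $E\otimes P$ are of class $D$. For an abelian subvariety $B$, the bundle $E|_B$ is of class $D|_B$.
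\item[(2)] If $\Delta\equiv cD$ is an effective $\mathbb Q$-divisor with $0\leq c<1$, then $E\otimes\cJ(\Delta)$ is IT$^0$. In particular, taking $\Delta=0$, the bundle $E$ is IT$^0$.
\end{itemize}
\end{lemm}

\begin{proof}
(1) Choose $b\in A$ with $Mb=a$. The pullbacks of the three bundles under multiplication by $M$ are $\bigoplus\tau_b^*N_j$, $\bigoplus N_j\otimes\pi_M^*P$ and $\bigoplus N_j|_B$.

(2) By (1), it is enough to show that $\cG=E\otimes\cJ(\Delta)$ has no higher cohomology. By (b), we have $\pi_M^*\cG\simeq\bigoplus_jN_j\otimes\cJ(\pi_M^*\Delta)$. This sheaf has no higher cohomology by (c), because $N_j-\pi_M^*\Delta\equiv(1-c)\pi_M^*D$ is ample. Finally, the trace map makes $\cG$ a direct summand of $\pi_{M*}\pi_M^*\cG$.
\end{proof}

\subsection{The difference map}
The next statement is the heart of the proof. For a line bundle $E$ and $Q=\cO_A$, it says that a base point of $E$ at $o$ is also a base point of $E\otimes P^{-1}$ for every $P\in V(\cO_Z)$.

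\begin{prop}\label{key}
Let $E$ be an IT$^0$ vector bundle on $A$. Let $Z\subseteq A$ be a closed subscheme such that $\tau_a^*E\otimes\cI_Z$ is IT$^0$ for all $a\in A$. Then
$$W_E(Q\otimes P^{-1})\subseteq W_E(Q)$$
for all $P\in V(\cO_Z)$ and all $Q\in\Pic^0(A)$.
\end{prop}

\begin{proof}
Since $\tau_a^*Q\simeq Q$, the hypotheses also hold for $E\otimes Q$, so we may take $Q=\cO_A$. Let $\lambda$ be a linear form on $E(o)$ which vanishes on $W_E(\cO_A)$, and let $s\in H^0(A,E\otimes P^{-1})=\Hom(P,E)$. We must show that $\lambda(s(o))=0$.

Consider the projections $\pr_1,\pr_2\colon Z\times Z\to Z$, the diagonal $\iota\colon Z\to Z\times Z$, and the difference map
$$\delta\colon Z\times Z\to A,\qquad (x,y)\mapsto x-y.$$
The morphism $\delta\circ\iota$ factors through the reduced point $o$, so $\iota^*\delta^*E=E(o)\otimes\cO_Z$. Restriction to the diagonal, followed by $\lambda$, therefore gives a morphism
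$$\rho\colon\delta^*E\to\iota_*\cO_Z.$$

We first push $\rho$ forward by $\pr_2$, which is flat and projective. On the fibre over $y\in Z$, the bundle $\delta^*E$ is the last term of
$$0\to\tau_{-y}^*E\otimes\cI_Z\to\tau_{-y}^*E\to(\tau_{-y}^*E)|_Z\to 0.$$
The first two terms have no higher cohomology. So the last term has none either, and each of its sections is the restriction of $\tau_{-y}^*u$ for some $u\in H^0(A,E)$. By base change and Nakayama's lemma, $R^i\pr_{2*}\delta^*E=0$ for $i>0$, and $\pr_{2*}\delta^*E$ is generated by the sections $\delta^*u$ with $u\in H^0(A,E)$. But $\rho(\delta^*u)$ is the constant $\lambda(u(o))$, which is zero. Hence $\pr_{2*}\rho=0$.

Put $P_Z=P|_Z$ and tensor $\rho$ with $\pr_2^*P_Z$ to obtain
$$\rho_P\colon\delta^*E\otimes\pr_2^*P_Z\to\iota_*P_Z.$$
By the projection formula, $\pr_{2*}\rho_P=0$ and the source has no higher direct images under $\pr_2$. The target has none because $\pr_2\circ\,\iota=\mathrm{id}$. The Leray spectral sequence now gives
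\begin{equation}\label{zero}
H^i(\rho_P)=H^i(\pr_{2*}\rho_P)=0\qquad\text{for all } i\geq 0.
\end{equation}

We now use the other projection. As $P\in\Pic^0(A)$, there is an isomorphism $\pr_1^*P_Z\simeq\delta^*P\otimes\pr_2^*P_Z$, obtained by restricting the corresponding isomorphism on $A\times A$. On the diagonal of $A$ the latter is an automorphism of $P$, hence a scalar, and we normalize this scalar to be $1$. Thus $\delta^*s$ defines a morphism
$$\sigma\colon\pr_1^*P_Z\to\delta^*E\otimes\pr_2^*P_Z.$$
Along the diagonal, $\delta^*s$ is the constant vector $s(o)$. So $\rho_P\circ\sigma$ is $\lambda(s(o))$ times the restriction map $\pr_1^*P_Z\to\iota_*P_Z$. Since $P\in V(\cO_Z)$, there is a nonzero class $\xi\in H^i(Z,P_Z)$ for some $i\geq 0$. By (\ref{zero}),
$$0=H^i(\rho_P\circ\sigma)(\pr_1^*\xi)=\lambda(s(o))\cdot\iota^*\pr_1^*\xi=\lambda(s(o))\cdot\xi.$$
Therefore $\lambda(s(o))=0$.
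\end{proof}

\section{The main result}

Theorem \ref{result} will follow from a statement on global generation.

\begin{theo}\label{main}
Let $D$ be an ample $\mathbb Q$-divisor on an abelian variety $A$, satisfying \textup{(\ref{degree})} for every nonzero abelian subvariety $B\subseteq A$. Then every vector bundle $E$ of class $D$ is globally generated.
\end{theo}

\subsection{The proof of Theorem \ref{main}}
We use induction on $g=\dim A$, starting from the trivial case $g=0$. Let $g\geq 1$. All translates of $E$ are of class $D$, so it is enough to prove that $W_E(\cO_A)=E(o)$.

\medskip
\noindent\emph{Step 1: a subscheme.}
Choose a rational number $0<c<1$ with $((cD)^g)>g^g$. For $k$ large and divisible, $h^0(A,kcD)=k^g((cD)^g)/g!$ exceeds
$$\dim\cO_A/\cI_o^{kg}=\binom{kg+g-1}{g}=\frac{k^gg^g}{g!}+O(k^{g-1}).$$
Hence some $H\in|kcD|$ has multiplicity at least $kg$ at $o$. Put $\Delta=\frac1kH\equiv cD$ and define $Z$ by $\cI_Z=\cJ(\Delta)$. By Lemma \ref{class}, Proposition \ref{key} applies to $E$ and $Z$. By (a), we have $o\in Z\neq A$, so the $\cO_A$-module $\cO_Z$ is not locally free.

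\medskip
\noindent\emph{Step 2: an abelian subvariety of $\Pic^0(A)$.}
In this step we write the group law of $\Pic^0(A)$ additively. The set
$$S:=\{P\in\Pic^0(A)\mid W_E(Q+P)\subseteq W_E(Q)\text{ for all }Q\in\Pic^0(A)\}$$
is stable under addition. It contains $-V(\cO_Z)$ by Proposition \ref{key}. By Lemma \ref{fourier} (1), it therefore contains an irreducible closed subset $Y$ of positive dimension.

Fix $P_1\in Y$ and put $Y_0=Y-P_1$. The irreducible closed sets $Y_0\subseteq Y_0+Y_0\subseteq\cdots$ stabilize, say from the $m$-th on, to a set $T$ with $0\in T$ and $T+T=T$. For $P\in T$, the inclusion $P+T\subseteq T$ is an equality by dimension, so $-P\in T$. Thus $T$ is a nonzero abelian subvariety. With $P_0=mP_1$, the coset $P_0+T$ is the sum of $m$ copies of $Y$, and so lies in $S$. In particular,
\begin{equation}\label{coset}
W_E(P_0\otimes P)\subseteq W_E(\cO_A)\qquad\text{for all }P\in T.
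\end{equation}

\medskip
\noindent\emph{Step 3: induction.}
By duality (\cite[Proposition 2.4.2]{BL}), we have $T=q^*\Pic^0(A/B)$, where $q\colon A\to A/B$ is the quotient by an abelian subvariety $B\neq A$, possibly zero. Put $E'=E\otimes P_0$ and $F=q_*E'$. By Lemma \ref{class}, the bundles $(\tau_a^*E')|_B$ are of class $D|_B$, so $E'$ has no higher cohomology on the fibres of $q$. By base change, $F$ is a vector bundle with fibre $H^0(B,E'|_B)$ at the origin, and
$$H^i(A/B,F\otimes R)=H^i(A,E'\otimes q^*R)$$
for all $i$ and all $R\in\Pic^0(A/B)$. Since $E'$ is IT$^0$, so is $F$. Now consider the restriction maps
$$\bigoplus_{R\in\Pic^0(A/B)}H^0(A,E'\otimes q^*R)\longrightarrow H^0(B,E'|_B)\longrightarrow E'(o)=E(o).$$
The first is surjective by Lemma \ref{fourier} (2), applied to $F$ on $A/B$. The second is surjective by the induction hypothesis, applied to $D|_B$ and $E'|_B$. Together with (\ref{coset}), this gives
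$$E(o)=\sum_{P\in T}W_E(P_0\otimes P)\subseteq W_E(\cO_A),$$
as required. \qed

\subsection{The proof of Theorem \ref{result}}
The degrees $(L^{\dim B}\cdot B)$ are positive integers, so they attain a minimum in each of the finitely many dimensions that occur. Hence there is a rational number $0<t'<t$ such that $t'L$ still satisfies (\ref{degree}) for all nonzero $B$.

Choose $M\geq 1$ with $M^2t'\in\mathbb Z$, let $Q\in\Pic^0(A)$, and put
$$N=L^{M^2t'}\otimes Q,\qquad E=\pi_{M*}N.$$
Then $N\equiv\pi_M^*(t'L)$. Since $\pi_M$ is an \'etale Galois cover,
$$\pi_M^*E\simeq\bigoplus_{a\in\ker\pi_M}\tau_a^*N.$$
So $E$ is of class $t'L$, and it is globally generated by Theorem \ref{main}. As $H^1(A,E)=0$, the sequence $0\to\cI_o\otimes E\to E\to E(o)\to 0$ and the projection formula give
$$H^1(A,\pi_M^*\cI_o\otimes N)=H^1(A,\cI_o\otimes E)=0.$$
Thus $h^1_{\cI_o,L}(t')=0$, and $\beta(L)\leq t'<t$. \qed

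\begin{rema}
The inequality $(D^g)>g^g$ served only to produce $\Delta$ in Step 1. If $A$ is simple, then $B=0$ in Step 3 and no induction is needed. In that case the same proof shows that $\beta(L)\leq c$ whenever some effective $\mathbb Q$-divisor $\Delta\equiv cL$ has $\cJ(\Delta)\neq\cO_A$. Ito \cite{I2} proved this inequality, for arbitrary $A$, when the zero locus of $\cJ(\Delta)$ has an isolated point.
\end{rema}

\end{document}
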